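\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cR{\mathcal{R}}
\def\cH{\mathcal{H}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\e{\varepsilon}
\def\wn{\widetilde\nabla}
\def\geuc{g_{euc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Removable sets for continuous metrics]{Removable sets for continuous metrics\\ and Schoen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Tam proved that a continuous metric which achieves a non-positive Yamabe invariant is Einstein, provided its singular set has Minkowski co-dimension larger than two. We determine exactly which compact singular sets have this property, in every dimension $n\ge3$. They are the sets carrying no measure whose truncated Newtonian potential varies slowly. In particular, Hausdorff dimension less than $n-2$ is sufficient, while the conclusion fails for every set of positive $(n-2)$-dimensional measure and for some sets of zero $(n-2)$-dimensional Minkowski content. The same criterion governs the positive mass theorem. For $L^\infty$ metrics, we show that the known dimension bound $n-3+\frac2n$ is optimal.
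\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the size of the singular set in the following conjecture of Schoen.

\begin{conj}[see Conjecture 1.5 in \cite{LM}]\label{conj}
Let $M^n$ be a closed manifold with $\sigma(M)\le0$. An $L^\infty$ metric which is smooth with scalar curvature $\cR\ge0$ off a closed submanifold of co-dimension at least three is Ricci flat and extends smoothly to $M$.
\end{conj}

An $L^\infty$ metric is a measurable metric which is uniformly equivalent to a smooth one. The Yamabe invariant is
$$\sigma(M)=\sup_{\mathcal C}\inf_{g\in\mathcal C}\ \mathrm{Vol}(M,g)^{\frac2n-1}\int_M\cR_g\,dV_g,$$
where $\mathcal C$ runs over the smooth conformal classes. When $\sigma(M)\le0$, a smooth metric of unit volume with $\cR\ge\sigma(M)$ is Einstein with $\cR=\sigma(M)$ \cite{Sc}. The model case is the torus.

Conjecture \ref{conj} holds for $n=3$ by Li--Mantoulidis \cite{LM}; see Kazaras \cite{Ka} for results when $n=4$. It fails for $n\ge8$ by Cecchini--Frenck--Zeidler \cite{CFZ}. For \emph{continuous} metrics, Lee and Tam \cite{LT} obtained the Einstein conclusion in all dimensions when the $\e$-neighborhoods of the singular set $\Sigma$ satisfy
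\begin{equation}\label{e-LT}
\mathrm{Vol}(\Sigma(\e))\le C\e^{2+a}\quad\text{for some }a>0.
\end{equation}
Burkhardt-Guim \cite{BG} proved a smoothing theorem under a condition of this kind for $L^\infty$ metrics close to the Euclidean one. She asked whether Hausdorff dimension can be used instead, and what happens when the $(n-2)$-dimensional Minkowski content is finite or zero. Antonelli--Sz\'ekelyhidi \cite{AS} extended continuous Einstein metrics across sets of Assouad co-dimension larger than two. Larger singular sets are allowed under Sobolev bounds on the metric; see \cite{JSZ}.

We give a condition on $\Sigma$ which is both necessary and sufficient. For a finite positive measure $\mu$ with compact support in a Riemannian manifold, put
$$U_r(x)=U^\mu_r(x)=\int\big(r+d(x,y)\big)^{2-n}\,d\mu(y).$$

\begin{defn}
A nonzero measure $\mu$ as above is \emph{slow} if
$$\lim_{r\to0}\ \sup_x\ \frac{r^{2-n}\mu(B(x,r))}{U^\mu_r(x)}=0.$$
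\end{defn}

This notion does not depend on the background metric. It says that $U_r/U_{2r}\to1$ uniformly as $r\to0$.

\begin{thm}\label{main}
Let $M^n$, $n\ge3$, be a closed manifold with $\sigma_0=\sigma(M)\le0$, and let $\Sigma\subsetneq M$ be compact.
\begin{enumerate}
\item[(a)] Suppose $\Sigma$ carries no slow measure. Let $g_0$ be a continuous metric of unit volume which is smooth with $\cR(g_0)\ge\sigma_0$ on $M\setminus\Sigma$. Then there are a smooth Einstein metric $G$, of unit volume and scalar curvature $\sigma_0$, and a bi-Lipschitz homeomorphism $\Psi$ of $M$ which is an isometry from $(M,d_{g_0})$ to $(M,d_G)$. On $M\setminus\Sigma$, the map $\Psi$ is smooth and $g_0=\Psi^*G$.
\item[(b)] Suppose $\Sigma$ carries a slow measure. Then $M$ has a continuous metric which is smooth with $\cR\ge1$ on $M\setminus\Sigma$. In particular the conclusion of {\rm(a)} fails for $\Sigma$.
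\end{enumerate}
\end{thm}

In terms of the usual notions of size, this gives the following.

\begin{cor}\label{cor}
\begin{enumerate}
\item[(i)] Case {\rm(a)} occurs if $\Sigma$ has Hausdorff dimension less than $n-2$, or is a countable union of such sets.
\item[(ii)] Case {\rm(b)} occurs whenever $\cH^{n-2}(\Sigma)>0$. This includes every smooth submanifold of co-dimension two.
\item[(iii)] Let $\omega:(0,1)\to(0,1)$ satisfy $\log\omega(\e)/\log\e\to0$ as $\e\to0$. Then case {\rm(b)} occurs for a Cantor set with $\mathrm{Vol}(\Sigma(\e))\le C\e^2\omega(\e)$ for small $\e$.
\end{enumerate}
\end{cor}

Thus $\e^a$ in \eqref{e-LT} cannot be replaced by any function of the form $\e^{o(1)}$, and zero capacity is not sufficient. Together with Theorem \ref{t-flow}, this answers both questions of Burkhardt-Guim in the setting of continuous metrics on closed manifolds.

The criterion is the same for asymptotically flat (AF) manifolds, which we understand as in \cite[Definition 5.1]{LT}.

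\begin{thm}\label{pmt}
Let $(M^n,g_0)$, $n\ge3$, be AF, with $g_0$ continuous on $M$ and smooth with $\cR\ge0$ off a compact set carrying no slow measure. Then every end has nonnegative ADM mass. If some end has zero mass, then $(M,d_{g_0})$ is isometric to Euclidean space and $g_0$ is flat off that set.

Conversely, if a compact set $\Sigma\subset\R^n$ carries a slow measure, then $\R^n$ has continuous AF metrics of negative mass, arbitrarily $C^0$-close to $\geuc$, which are smooth with $\cR\ge0$ off $\Sigma$.
\end{thm}

For $L^\infty$ metrics, Khuri--Wang--Wang \cite{KWW} proved that the mass is nonnegative if the singular set has dimension less than $n-3+\frac2n$. Bi--Zhu \cite{BZ} obtained an obstruction on enlargeable spaces under the same bound for the Assouad dimension; see also Wang--Wang--Xie \cite{WWX} for tori. Finding the true threshold between $n-3+\frac2n$ and $n-2$ is posed as an open problem in \cite{KWW}, and a model computation in \cite{BZ} points to the former value. We confirm this.

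\begin{thm}\label{linfty}
Let $n\ge3$ and $s>n-3+\frac2n$. There is an AF $L^\infty$ metric on $\R^n$ of negative mass which is smooth with $\cR\ge0$ off a self-similar Cantor set of dimension less than $s$. Every closed $n$-manifold has an $L^\infty$ metric which is smooth with $\cR\ge1$ off a compact set of Assouad dimension less than $s$.
\end{thm}

So continuity cannot be dropped from Corollary \ref{cor}(i), even on $T^3$. We do not treat $L^\infty$ metrics at the dimension $n-3+\frac2n$ itself.

The idea behind Theorem \ref{main}(b) is as follows. Negative mass placed on $\Sigma$ makes a harmonic conformal factor decrease toward $\Sigma$, so that lengths shrink, as in the drawstrings of Kazaras--Xu \cite{KX}. We repeatedly undo the shrinking by a diffeomorphism which is a small dilation near most of the mass. For a slow measure there are enough scales to do this.

Section \ref{s-pre} recalls the $h$-flow and collects properties of slow measures. In Section \ref{s-flow} we show that a flow which loses its scalar curvature bound produces a slow measure. Sections \ref{s-exp} and \ref{s-loc} contain the construction. Theorem \ref{main} is proved in Section \ref{s-cpt}, and Theorems \ref{pmt} and \ref{linfty} in Section \ref{s-af}. All manifolds are connected and of dimension $n\ge3$.

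\section{Preliminaries}\label{s-pre}

\subsection{The $h$-flow from a continuous metric}

Let $h$ be a smooth metric with connection $\wn$. The $h$-flow, or Ricci--DeTurck flow, is
$$\partial_tg=-2\Ric+L_Wg,\qquad W^k=g^{pq}(\Gamma^k_{pq}-\widetilde\Gamma^k_{pq}).$$
With $\Box=\partial_t-\Delta_{g(t)}-W\cdot\nabla$, it satisfies
\begin{equation}\label{e-evol}
\Box\cR=2|\Ric|^2,\qquad\partial_t\,dV=(\operatorname{div}W-\cR)\,dV.
\end{equation}
The next statement combines \cite[Theorem 5.2]{Si} with \cite[Propositions 2.3, 3.1 and 5.1]{LT}. It involves no assumption on the size of $\Sigma$.

\begin{prop}\label{p-h}
Let $g_0$ be continuous on $M$ and smooth with $\cR\ge\sigma_0$ off a compact set $\Sigma$. Assume that $M$ is closed and $\sigma_0\in\R$, or that $(M,g_0)$ is AF and $\sigma_0=0$. Then there are a smooth metric $h$, Euclidean far out on each end, and an $h$-flow $g(t)$, $0<t\le T$, such that:
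\begin{enumerate}
\item[(i)] $g(t)\to g_0$ uniformly on $M$ and in $C^\infty_{loc}(M\setminus\Sigma)$ as $t\to0$;
\item[(ii)] $\frac12h\le g(t)\le2h$ and $|\wn^kg(t)|\le C_kt^{-k/2}$ for all $k$;
\item[(iii)] $\liminf_{t\to0}\inf_{M\setminus\Sigma(b)}\cR(g(t))\ge\sigma_0$ for every $b>0$;
\item[(iv)] in the AF case, $g(t)$ is AF and the mass of each end is at most its mass for $g_0$.
\end{enumerate}
\end{prop}

In normal coordinates on a ball of radius $\sqrt t$, the oscillation of $g(t)$ tends to zero uniformly, by (i). Interpolation with (ii) gives
\begin{equation}\label{e-small}
\lim_{t\to0}\ t\sup_M|\Rm(g(t))|=0.
\end{equation}

\subsection{Basic facts on slow measures}

\begin{lma}\label{l-slow}
Let $\mu$ be slow. The following hold uniformly in $x$ as $r\to0$.
\begin{enumerate}
\item[(i)] $r\int(r+d(x,y))^{1-n}d\mu(y)=o(U_r(x))$.
\item[(ii)] For fixed $K$, we have $U_{r'}(x')=(1+o(1))U_r(x)$ whenever $d(x,x')\le Kr$ and $r/K\le r'\le Kr$.
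\item[(iii)] $U_r(x)\le C_\delta r^{-\delta}$ and $\mu(B(x,r))\le C_\delta r^{n-2-\delta}$ for every $\delta>0$.
\end{enumerate}
Moreover, if $\chi$ is Lipschitz, $0\le\chi\le1$ and $\chi\mu\ne0$, then $\chi\mu$ is slow.
\end{lma}

\begin{proof}
In (i), the region $d\ge Kr$ contributes at most $U_r/K$. The rest contributes at most $r^{2-n}\mu(B(x,Kr))=o(U_r)$. Since $K$ is arbitrary, (i) follows. Hence the derivatives of $\log U_r(x)$ in $r$ and $x$ are $o(1/r)$, which gives (ii) and (iii).

By (iii), $\int d(x,y)^{3-n}d\mu(y)\le C$, so $\chi(x)U^\mu_r(x)\le U^{\chi\mu}_r(x)+C$. Therefore
$$r^{2-n}(\chi\mu)(B(x,r))\le(\chi(x)+Cr)\,o(U_r^\mu(x))=o\big(U_r^{\chi\mu}(x)+1\big).$$
Finally, $U_r^{\chi\mu}(x)\ge c>0$ whenever the left side is nonzero.
\end{proof}

A compact set is \emph{polar} if it carries no nonzero measure $\nu$ of finite energy $\int U^\nu_0\,d\nu$. We use three facts from \cite[Chapter 8]{Ma}. A compact set of finite $\cH^{n-2}$ measure is polar. A compact set of positive $\cH^{n-2}$ measure has a compact subset of finite positive measure. It also carries a nonzero measure with $\mu(B(x,r))\le r^{n-2}$ for all $x,r$.

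\begin{lma}\label{l-polar}
Suppose $\cH^{n-2}(\Sigma)>0$, or $\Sigma$ carries a slow measure. Then $\Sigma$ carries a slow measure whose support is polar and lies in a coordinate chart.
\end{lma}

\begin{proof}
A cutoff as in Lemma \ref{l-slow} takes care of the chart. If $\cH^{n-2}(\Sigma)=0$, then $\Sigma$ is polar and we are done. Otherwise take $\mu_0\ne0$ with polar support in $\Sigma$ and $\mu_0(B(x,r))\le r^{n-2}$.

Given $\mu_{j-1}\le\mu_0$ and $r>0$, let $\nu_r$ maximize $\int U^\nu_r\,d\nu-2(j+1)\nu(\Sigma)$ over the weakly compact set $0\le\nu\le\mu_{j-1}$. Variations which decrease $\nu_r$ show that $U_r^{\nu_r}\ge j+1$ on $\supp\nu_r$. Comparison with $\mu_{j-1}$ shows that $\nu'_r=\mu_{j-1}-\nu_r$ satisfies
$$\int U_r^{\nu'_r}\,d\nu'_r\le2(j+1)\mu_0(\Sigma).$$
Every weak limit of $\nu'_r$ as $r\to0$ thus has finite energy, and so is zero. Put $\mu_j=\nu_{r_j}$, where $r_j$ is chosen to make the mass of $\mu_{j-1}-\mu_j$ very small.

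If these masses decrease fast enough, then $\mu=\lim\mu_j$ is nonzero and $U^\mu_{r_j}\ge j$ on $\supp\mu$ for all $j$. Hence $U^\mu_r(x)\to\infty$ uniformly over those $x$ for which $B(x,r)$ meets $\supp\mu$. Since $\mu(B(x,r))\le r^{n-2}$, the measure $\mu$ is slow.
\end{proof}

\section{A conservation law and the scalar curvature bound}\label{s-flow}

Pairing the scalar curvature with a backward heat flow is an idea used in \cite{BG}, following Bamler and Chen. Here we add an absorption term which makes the pairing exactly constant.

\begin{thm}\label{t-flow}
In Proposition \ref{p-h}, suppose $\Sigma$ carries no slow measure. Then $\cR(g(t))\ge\sigma_0$ on $M\times(0,T]$.
\end{thm}

\begin{proof}
Suppose not. By the maximum principle the bound fails at arbitrarily small times. After decreasing $T$, we may assume by \eqref{e-small} that $T\le1$, that $|\Ric|\le1/(8t)$, and that $\cR(x_1,T)<\kappa<\sigma_0$ for some $x_1$ and $\kappa$. Distances are taken with respect to $h$.

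\emph{Step 1: a conserved measure.} Choose a smooth, positive, bounded, nondecreasing function $\e_1$ on $(0,\infty)$ with $\e_1(0+)=0$ and $t(\kappa-\cR)\le\e_1(t)$. Then $\Lambda(t)=\int_t^\infty\e_1(s)s^{-2}ds$ satisfies
$$\kappa-\cR\le\Lambda,\qquad-\Lambda/t\le\Lambda'\le0,\qquad\lim_{t\to0}t\Lambda(t)=0.$$
Given $b>0$, let $0\le\zeta\le1$ be smooth, equal to $1$ on $\Sigma(b)$ and supported in $\Sigma(2b)$. Choose $t_0<\min(b,T/2)$ so small that $\cR(\cdot,t_0)\ge\kappa$ off $\Sigma(b)$ and $|\wn^k\zeta|\le t_0^{-k/2}$ for $k\le3$. The constants below are independent of $b$ and $t_0$.

Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. On $[t_0,T]$ solve
$$\Box f=-qf,\qquad q=t^{-1}\chi(f/\Lambda),\qquad f(t_0)=\Lambda(t_0)\zeta.$$
For this equation $0$ and $\kappa-\cR$ are subsolutions and $2\Lambda$ is a supersolution. Hence
\begin{equation}\label{e-f}
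(\kappa-\cR)_+\le f\le2\Lambda.
\end{equation}
Parabolic estimates at scale $\sqrt t$ give $|\nabla f|\le C\Lambda t^{-1/2}$, so $|\nabla q|\le Ct^{-3/2}$. Let $w>0$ solve
$$-\partial_tw=\Delta w-W\cdot\nabla w-(\cR+q)w,\qquad w(T)=\Big(\int_Mf(T)\,dV\Big)^{-1}.$$
By \eqref{e-f}, $w(T)\le C$. Put $p_t=fw\,dV_{g(t)}$. For a time-independent function $\varphi$, \eqref{e-evol} gives
\begin{equation}\label{e-FP}
\frac d{dt}\int\varphi\,dp_t=\int\big(\Delta\varphi+(2\nabla\log w-W)\cdot\nabla\varphi\big)\,dp_t.
\end{equation}
In particular each $p_t$ is a probability measure. In the AF case the geometry is bounded on $[t_0,T]$ and $f$ has Gaussian decay, which justifies the maximum principles and integrations by parts in this proof.

\emph{Step 2: the measure moves at the parabolic rate.} Let $\phi=\log w$. In the Ricci flow gauge, the Bochner formula gives
\begin{align*}
(-\partial_t-\Delta-2\nabla\phi\cdot\nabla)|\nabla\phi|^2
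&\le-4\Ric(\nabla\phi,\nabla\phi)-2\nabla(\cR+q)\cdot\nabla\phi\\
&\le\frac{|\nabla\phi|^2}{2t}+Ct^{-3/2}|\nabla\phi|.
\end{align*}
Since $\nabla\phi(T)=0$, comparison with a large multiple of $1/t$ yields
\begin{equation}\label{e-grad}
|\nabla\log w|\le Ct^{-1/2}.
\end{equation}
For $x\in M$ and $r\le1$, mollify $d(x,\cdot)$ to get $\rho$ with $|\rho-d(x,\cdot)|\le r$ and $|\wn\rho|+r|\wn^2\rho|\le C$. The functions $\varphi=e^{\pm\rho/r}$ satisfy
\begin{equation}\label{e-test}
|\Delta\varphi|+t^{-1/2}|\nabla\varphi|\le C(r^{-2}+r^{-1}t^{-1/2})\varphi.
\end{equation}
Let $\nu=p_{t_0}$. Since $|W|\le Ct^{-1/2}$, \eqref{e-FP}--\eqref{e-test} show that for each fixed $c\in(0,1]$,
\begin{equation}\label{e-comp}
\int e^{-d(x,y)/(c\sqrt t)}\,dp_t(y)\asymp\int e^{-d(x,y)/(c\sqrt t)}\,d\nu(y),\qquad t_0\le t\le T.
\end{equation}
By \eqref{e-grad}, $w(y,t)\le e^{Cd(x,y)/\sqrt t}w(x,t)$. Taking $c$ small and using \eqref{e-f}, we obtain
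\begin{equation}\label{e-ball}
\nu(B(x,\sqrt t))\le C\Lambda(t)\,t^{n/2}\,w(x,t).
\end{equation}

\emph{Step 3: $w$ is bounded by the potential of $\nu$.} Fix $x$ and $t\in[t_0,T/2]$. Let $k(y,s)$, $s>t$, solve $\Box k=\cR k$ with $k\,dV\to\delta_x$ as $s\downarrow t$. Then
$$\frac d{ds}\int\varphi k\,dV=\int(\Delta\varphi-W\cdot\nabla\varphi)k\,dV.$$
By \eqref{e-test}, $\int e^{d(x,y)/\sqrt s}k(y,s')\,dV\le C$ for $t<s'\le s$. The local $L^1$--$L^\infty$ estimate on $B(y,\sqrt s)\times(s/2,s]$ then gives
$$k(y,s)\le Cs^{-n/2}e^{-d(x,y)/\sqrt s}\qquad\text{for }s\ge2t.$$
The function $I(s)=\int wk\,dV$ satisfies $I(t)=w(x,t)$, $I(T)\le C$ and $I'=\int(\cR+q)wk\,dV$. On $[t,2t]$ we use $I'\ge-CI/s$. On $[2t,T]$ we use $I'\ge-|\kappa|I-\int k\,dp_s$, which follows from \eqref{e-f}. With \eqref{e-comp} this gives
$$w(x,t)\le C+C\int_{2t}^T\!\!\int s^{-n/2}e^{-d(x,y)/\sqrt s}\,d\nu(y)\,ds\le C+CU^\nu_{\sqrt t}(x).$$

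Combining this with \eqref{e-ball},
$$r^{2-n}\nu(B(x,r))\le Cr^2\Lambda(r^2)\big(1+U^\nu_r(x)\big),\qquad t_0\le r^2\le T/2.$$
The probability measure $\nu$ is supported in $\Sigma(2b)$. As $b\to0$, a subsequence converges weakly to a probability measure $\mu$ on $\Sigma$ which satisfies the same inequality for all $r^2\le T/2$. Now $r^2\Lambda(r^2)\to0$, and $U^\mu_r(x)\ge c>0$ when $B(x,r)$ meets $\Sigma$. So $\mu$ is slow, a contradiction.
\end{proof}

\section{Expanding a singular measure}\label{s-exp}

In this section and the next we work in $\R^n$. A \emph{$\lambda$-similarity} is a map $x\mapsto\lambda Ox+v$ with $O$ orthogonal. A smooth map $\Theta:\R^n\to\R^n$ is \emph{admissible} for $\lambda$ if $\Theta-\mathrm{id}$ has compact support, called the support of $\Theta$, and
$$|D\Theta-I|\le C_0\sqrt{\lambda-1}.$$
Here $C_0=C_0(n)$ is fixed by the proof of Lemma \ref{l-twist}. We always take $1<\lambda\le\lambda_0(n)$, with $\lambda_0$ so close to $1$ that admissible maps are $2$-bi-Lipschitz diffeomorphisms.

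We use the following theorem of De Philippis--Rindler \cite[Corollary 1.12]{DR}. \emph{Let $T_1,\dots,T_n$ be finite $\R^n$-valued measures whose divergences are finite measures, and let $\nu$ be a finite measure which is singular with respect to Lebesgue measure. Then the densities $dT_i/d\nu$ are linearly dependent $\nu$-a.e.}

The next lemma is a variant of results of Alberti--Marchese \cite{AM}. De Masi--Marchese \cite{DM} use such results to prescribe Jacobians on singular measures.

\begin{lma}\label{l-lin}
For a finite singular measure $\nu$ there is a Borel unit vector field $e$ with the following property. For every Borel function $a$ with $|a|\le1$ and every $\xi>0$, the field $ae$ lies in the $L^2(\nu)$-closure of
$$\{\nabla\psi:\ \psi\in C^\infty_c(\R^n),\ |\psi|\le\xi,\ |\nabla\psi|\le1\}.$$
\end{lma}

\begin{proof}
Consider the densities $dT/d\nu$ of all $T$ as above, and take a countable $L^1(\nu)$-dense subset. At $\nu$-a.e.\ point its values span a proper subspace. So there is a Borel unit field $e$ with $e\cdot dT/d\nu=0$ a.e.\ for every such $T$.

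Suppose the assertion fails. By convexity there is $F\in L^2(\nu;\R^n)$ with
$$c:=\sup_\psi\int F\cdot\nabla\psi\,d\nu<\int aF\cdot e\,d\nu.$$
By the Hahn--Banach and Riesz theorems, there are finite measures $S$ and $m$ with $\|S\|\le c$ and
$$\int F\cdot\nabla\psi\,d\nu=\int\nabla\psi\cdot dS+\int\psi\,dm\qquad\text{for all }\psi\in C_c^\infty.$$
The divergence of $T=F\nu-S$ is then a finite measure. Hence $\int aF\cdot e\,d\nu=\int ae\cdot\frac{dS}{d\nu}\,d\nu\le c$, a contradiction.
\end{proof}

\begin{lma}\label{l-twist}
Let $\nu$ be a finite singular measure on a bounded open set $O$, and let $\e>0$. There is an admissible map supported in $O$ which is locally a $\lambda$-similarity on an open set $O'\subset O$ with $\nu(O\setminus O')\le\e$.
\end{lma}

\begin{proof}
We may assume $\nu(O)=1$, and it suffices to get $\nu(O\setminus O')\le C\e$ for small $\e$. Put $\xi=\e\sqrt{\lambda-1}$.

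We first corrugate a hyperplane, following Nash and Kuiper \cite{Ku}. Choose $\alpha\le C\sqrt{\lambda-1}$ so that $\lambda\cos(\alpha\sin s)$ has mean $1$. Let $(\gamma_1,\gamma_2)$ be a periodic primitive of $(\lambda\cos(\alpha\sin s)-1,\ \lambda\sin(\alpha\sin s))$. Starting from $F_0(x')=(x',0)$ on $\R^{n-1}$, put
$$F_i=F_{i-1}+k_i^{-1}\big(\gamma_1(k_ix_i)\,\partial_iF_{i-1}+\gamma_2(k_ix_i)\,N_{i-1}\big),\qquad1\le i\le n-1,$$
where $N_i$ is the upward unit normal of $F_i$. Up to errors $O(1/k_i)$, this step replaces $\partial_iF_{i-1}$ by $\lambda(\cos\vartheta\,\partial_iF_{i-1}+\sin\vartheta\,N_{i-1})$ with $|\vartheta|\le\alpha$, and keeps the other partial derivatives. Take $1\ll k_1\ll\dots\ll k_{n-1}$. Then $F=F_{n-1}$ satisfies
$$|F^*\geuc-\lambda^2\geuc|\le\xi,\qquad|dF-dF_0|\le C\sqrt{\lambda-1},$$
and $|F-F_0|$ is as small as we wish.

Let $e$ be given by Lemma \ref{l-lin}. Choose finitely many disjoint compact sets $K_j\subset O$, of total measure at least $1-\e$, and unit vectors $e_j$ with $|e-e_j|\le\xi$ on $K_j$. Take cutoffs $\chi_j$ with disjoint supports in $O$ and equal to $1$ near $K_j$. On $\supp\chi_j$, in orthonormal coordinates with last axis $e_j$, put
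$$\Theta_1(x)=x+\chi_j(x)(F-F_0)(x').$$
Let $\Theta_1=\mathrm{id}$ elsewhere. If $|F-F_0|$ is small enough, then $|D\Theta_1-I|\le C\sqrt{\lambda-1}$.

Put $a=\lambda N_{n-1}-e_j$ on $K_j$ and $a=0$ elsewhere. Then $|a|\le C\sqrt{\lambda-1}$, and $D\Theta_1+a\otimes e$ is within $C\xi$ of $\lambda SO(n)$ on each $K_j$. Apply Lemma \ref{l-lin} to the components of $a$. This gives a map $\psi$ with $|D\psi|\le C\sqrt{\lambda-1}$ for which $\sup|\psi|$ and $\|D\psi-a\otimes e\|_{L^2(\nu)}$ are as small as we wish. So $\Theta_2=\Theta_1+(\sum\chi_j)\psi$ satisfies $|D\Theta_2-I|\le C\sqrt{\lambda-1}$, and $D\Theta_2$ is within $C\xi$ of $\lambda SO(n)$ on a compact set $K\subset O$ with $\nu(K)\ge1-2\e$.

Take a cubical grid of mesh $s$ so small that every cube meeting $K$ lies in $O$, and $D\Theta_2$ oscillates by at most $\xi$ on it. Translate the grid so that the points within $\e s$ of the faces have measure at most $2n\e$. On each cube meeting $K$ there is a $\lambda$-similarity $A$ with $s^{-1}|A-\Theta_2|+|DA-D\Theta_2|\le C\xi$. Use a cutoff to replace $\Theta_2$ by $A$ at distance at least $\e s/2$ from the faces. This changes the derivative by at most $C\xi/\e=C\sqrt{\lambda-1}$ and gives the required map.
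\end{proof}

Lemma \ref{l-twist} says nothing about the scale at which the map becomes a similarity. We now show that this can happen before the potential exceeds a bound independent of the measure. The argument is in the spirit of the local entropy averages of \cite{HS}.

\begin{prop}\label{p-exp}
For $0<\e<1$ there is $A=A(n,\lambda,\e)$ with the following property. Let $\nu$ be a finite measure with polar support in a cube of side $\ell$. Then there are an admissible map $\Theta$ and a Borel set $F$ with $\nu(F)\ge(1-\e)\nu(\R^n)$ such that:
\begin{enumerate}
\item[(i)] $|\Theta-\mathrm{id}|\le\e\ell$, and $\Theta$ is supported within $\e\ell$ of $\supp\nu$;
\item[(ii)] for each $x\in F$ there is $s(x)\in(0,\ell]$ such that $\Theta$ is a $\lambda$-similarity on $B(x,s(x))$ and $U^\nu_{s(x)}(x)\le A\ell^{2-n}\nu(\R^n)$.
\end{enumerate}
\end{prop}

\begin{proof}
Normalize so that $\ell=1$ and $\nu(\R^n)=1$. It suffices to get $\nu(F)\ge1-5\e$.

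Let $\mathcal D=\{0,\dots,b-1\}^n$, and let $\pi:\mathcal D^{\mathbb N}\to[0,1]^n$ be given by expansion in base $b$. A word $I$ determines a cylinder, also written $I$, and a closed cube $P_I$. For a digit $d\in\mathcal D$, put $\varphi(d)=b$ if some coordinate of $d$ is $0$ or $b-1$, and $\varphi(d)=b^{\frac12-n}$ otherwise. Extend $\varphi$ multiplicatively to words. Fix $b=b(n)$ so large that the average of $\log_b\varphi$ over $\mathcal D$ is less than $1-n$.

\emph{Step 1.} We claim that there are $N$ and $\alpha>0$, depending only on $n,\lambda,\e$, with the following property. For every probability measure $m$ on $\mathcal D^{\mathbb N}$ there are $1\le l\le N$, an admissible map $\theta$ supported in $(0,1)^n$, and a partition $X\cup Y\cup Z$ of the words of length $l$, such that $\theta$ is a $\lambda$-similarity on $3P_I$ for $I\in X$, is the identity on $P_I$ for $I\in Y$, and
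\begin{equation}\label{e-step}
m(Z)\le\e\,m(X),\qquad\sum_{I\in Y}m(I)^{1+\alpha}\varphi(I)^{-\alpha}\le1.
\end{equation}

The sum is convex in $\alpha$ and at most $1$ at $\alpha=0$, so $\alpha$ may always be decreased. By weak compactness, it is enough to find data which work in a neighborhood of a given $m$. Note that $m(I)$ is weakly continuous in $m$.

Suppose first that the singular part of $\pi_*m$ charges $(0,1)^n$. Choose an open set $O\subset(0,1)^n$ containing at least half of that singular mass and very little absolutely continuous mass. Apply Lemma \ref{l-twist} to the singular part on $O$, with a very small error. Let $X$ consist of the words with $3P_I\subset O'$, and $Y$ of those for which $P_I$ misses the support of $\theta$. For large $l$ we have $m(Z)<\e m(X)$. Then $m(Y)<1$, so the sum is less than $1$ for small $\alpha$. Both inequalities persist near $m$.

Otherwise take $\theta=\mathrm{id}$ and $X=Z=\emptyset$. Let $I_l$ be the word formed by the first $l$ digits of a sequence. If the sequence is mapped to the boundary of the cube, then $\varphi(I_l)=b^l$. For $m$-a.e.\ other sequence, $m(I_l)=O(b^{-nl})$ by Lebesgue's differentiation theorem. Hence
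$$\liminf_{l\to\infty}\ l^{-1}\log_b\big(\varphi(I_l)/m(I_l)\big)\ge\tfrac12\qquad m\text{-a.e.}$$
These functions are bounded below by $-n$. By Fatou's lemma, $\sum_Im(I)\log(m(I)/\varphi(I))<0$ for some length $l$. So the sum in \eqref{e-step} is again less than $1$ for small $\alpha$, and this persists near $m$. The claim is proved.

\emph{Step 2.} Take a randomly translated grid of mesh $\e/\sqrt n$, with all its $b$-adic subcubes. Each subcube $P$ has a word relative to the initial cube containing it, and hence a weight $\varphi(P)$. Write $\ell(P)$ for its side. The digits of any fixed point are independent and uniformly distributed. By the strong law of large numbers and Fubini's theorem, we can fix a translation for which all faces are $\nu$-null and, for $x$ outside a set of measure $\e$,
\begin{equation}\label{e-phi}
\varphi(P)\le A_1\ell(P)^{n-1}\qquad\text{for all grid cubes }P\ni x.
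\end{equation}
Here and below the constants $A_i$ depend only on $n,\lambda,\e$.

Declare the initial cubes of positive measure \emph{active}. In each active cube, apply Step 1 to the normalized restriction of $\nu$. Call its subcubes of positive measure \emph{finished}, \emph{active} or \emph{lost} according as they belong to $X$, $Y$ or $Z$, and repeat. By \eqref{e-step}, the lost cubes have total measure at most $\e$.

Consider the function equal to $(\nu(P)/\varphi(P))^\alpha$ on each cube $P$ active after $k$ rounds, and to $0$ elsewhere. By \eqref{e-step}, these functions form a nonnegative supermartingale, with initial value at most $1$. By the maximal inequality, for $x$ outside a set of measure $\e$, all active cubes $P\ni x$ satisfy $\nu(P)\le\e^{-1/\alpha}\varphi(P)$.

Removing these three exceptional sets leaves a set $F_0$ with $\nu(F_0)\ge1-3\e$. For $x\in F_0$, let $s(x)$ be the side of the finished cube containing $x$, or $0$ if $x$ remains active forever. A grid cube $P\ni x$ with $\ell(P)\ge s(x)$ lies at most $N$ levels below an active cube. So $\nu(P)\le A_2\ell(P)^{n-1}$ by \eqref{e-phi}. Consequently
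$$\nu\{x\in F_0:\ s(x)+|x-y|\le\rho\}\le A_3\rho^{n-1}\qquad\text{for all }y\text{ and }\rho>0.$$
Thus $\int_{F_0}(s(x)+|x-y|)^{2-n}d\nu(x)\le A_4$ for all $y$. Integrating in $y$,
$$\int_{F_0}U^\nu_{s(x)}(x)\,d\nu(x)\le A_4.$$
Since $\supp\nu$ is polar, $s>0$ a.e.\ on $F_0$. Remove the points where $U^\nu_{s(x)}(x)>A_4/\e$. Then stop after finitely many rounds, when all remaining points except a set of measure $\e$ are finished. This defines $F$.

The maps $\theta$ used so far have disjoint supports, each inside an initial cube. Together they define $\Theta$. A later map is supported where the earlier ones are the identity, so it does not affect the triples of the finished cubes. Both (i) and (ii) follow.
\end{proof}

\section{A local construction with negative mass}\label{s-loc}

Fix a slow probability measure $\mu$ on $\R^n$ with polar support. Then $U_0=\infty$ holds $\mu$-a.e. For an open cube $Q$ with center $x_Q$ and side $\ell(Q)$, put
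$$L(Q)=U_{\ell(Q)}(x_Q).$$
Let $G_Q$ be the Dirichlet Green function of $Q$, normalized to have singularity $|x-y|^{2-n}$. Given a small $\eta>0$, the \emph{core} $Q^\circ$ consists of the points of $Q$ at distance at least $\eta^2\ell(Q)$ from $\partial Q$. We call $Q$ \emph{balanced} if $0<\mu(Q)\le4^n\mu(Q^\circ)$. Decreasing $\eta$ enlarges the core, so it keeps a cube balanced.

\subsection{Passing to smaller cubes}

\begin{lma}\label{l-sel}
There is $C_1=C_1(n)\ge1$ with the following property. For $\eta$ less than a dimensional constant and $1<\lambda\le\lambda_0$, there is $\ell_0(\mu,\eta,\lambda)>0$ such that every balanced cube $Q$ with $\ell(Q)\le\ell_0$ contains finitely many disjoint balanced cubes $Q_i$, and supports an admissible map $\Theta$, as follows. Put
$$E=\bigcup_iQ_i^\circ,\qquad V(x)=\int_EG_Q(\Theta x,\Theta y)\,d\mu(y).$$
\begin{enumerate}
\item[(a)] $\Theta$ is a $\lambda$-similarity near each $\overline{Q_i}$. Also $L(Q_i)\le e^\eta L(Q)$ and $\diam Q_i\le\eta\dist(Q_i,\partial Q)$.
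\item[(b)] $V\le C_1\eta L(Q)$ on $\overline Q\setminus\bigcup Q_i$, and $V\ge C_1^{-1}\eta L(Q)$ on $\bigcup\partial Q_i$.
\item[(c)] $V(x)\ge e^{-\eta}\int_{Q^\circ}G_Q(x,y)\,d\mu(y)$ for $x\in Q$ near $\partial Q$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $\ell=\ell(Q)$, $L=L(Q)$ and $\tau=\eta^2$. Let $\beta\ll\tau$ be a small constant depending on $n$ and $\eta$. The constants $c,C$ are dimensional. The symbol $o(1)$ refers to $\ell\to0$ with $\eta,\lambda,\beta$ fixed, uniformly in $Q$.

\emph{Step 1: the stopping scale.} Since $\mu$ is slow, $\ell^{2-n}\mu(Q)=o(L)$. For fixed $\gamma>0$ and Borel sets $D$,
\begin{equation}\label{e-own}
U_r(x)=U_r^{\mu|_D}(x)+(1+o(1))L\qquad\text{if }B(x,\gamma\ell)\subset D\subset Q,\quad0<r\le\ell.
\end{equation}
Indeed, by Lemma \ref{l-slow}(i), replacing $r$ by $\ell$ changes the contribution of $\R^n\setminus D$ by $o(L)$. Moreover $U_\ell^{\mu|_D}(x)=o(L)$ and $U_\ell(x)=(1+o(1))L$.

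Define
$$r(x)=\inf\{r>0:\ U_r(x)\le(1+\eta)L\}.$$
This function is positive $\mu$-a.e. It is $1$-Lipschitz, because $U_{r+|x-x'|}(x')\le U_r(x)$. By Lemma \ref{l-slow}(ii), $r(x)=o(\ell)$ on $Q$, and for fixed $K$,
\begin{equation}\label{e-level}
U_{r'}(x)=(1+\eta+o(1))L\qquad\text{if }x\in Q,\quad0<r(x)/K\le r'\le Kr(x).
\end{equation}

\emph{Step 2: the map.} Let $Q'$ be the set of points of $Q$ at distance at least $\tau\ell/2$ from $\partial Q$. Apply Proposition \ref{p-exp} to $\mu|_{Q'}$ with $\e=\beta\tau$. This gives $\Theta$, $F$ and $s(x)$.

Take a grid of mesh $\beta\ell$, and call its cubes which meet $Q^\circ$ \emph{cells}. The cells lie at distance at least $3\tau\ell/4$ from $\partial Q$. Let $Z$ consist of the points of $Q'$ which are not in $F$ or are within $\beta^2\tau\ell$ of a face of the grid. After translating the grid, $\mu(Z)\le C\beta\tau\mu(Q)$. Call a cell $P$ \emph{good} if $\mu(Z\cap P)<\tau\mu(P)$. Since $Q$ is balanced, the other cells have total measure at most $C\beta\mu(Q^\circ)$.

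If $x$ lies in a cell and $x\notin Z$, then $U_{s(x)}(x)=(1+o(1))L$, by \eqref{e-own} and Proposition \ref{p-exp}(ii). Comparing with \eqref{e-level}, we get
\begin{equation}\label{e-sr}
s(x)>2r(x).
\end{equation}

\emph{Step 3: the cubes in a good cell $P$.} Take a new, randomly translated dyadic grid with largest side $\ell$. Let $\cS$ be the family of those maximal dyadic cubes $S$ with $\diam S\le\inf_Sr$ which meet $P$. They cover $\mu$-almost all of $P$. Since $r$ is $1$-Lipschitz,
$$r(x)/4\le\diam S\le r(x)\qquad\text{for }x\in S.$$
So only three side lengths are possible for the cube containing a given point. We can therefore fix the translation so that $\sum_S\mu(P\cap S\setminus S^\circ)\le C\tau\mu(P)$.

Put $m(S)=\mu(S\cap P)$ and $k(S,S')=(\diam(S\cup S'))^{2-n}$, and let
$$d(S)=\sum_{S'\in\cS}k(S,S')\,m(S').$$
For $x\in S$ and $y\in S'$ we have $\diam(S\cup S')\asymp r(x)+|x-y|$. Thus $d(S)\asymp U^{\mu|_P}_{r(x)}(x)$ for $x\in S\cap P$. Use \eqref{e-level} together with \eqref{e-own}, first for $D=Q$ and then for $D=P$. This gives a dimensional $c_1>0$ with
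\begin{equation}\label{e-deg}
d(S)\le C\eta L\ \text{ for all }S,\qquad d(S)\ge c_1\eta L\ \text{ if }S\text{ meets }P\setminus Z.
\end{equation}

Discard the cubes which miss $P\setminus Z$. The others lie in $P$, and by \eqref{e-sr} the map $\Theta$ is a $\lambda$-similarity near their closures. Next discard those with $\mu(S^\circ)\le\mu(S)/2$. Then discard a family of mass at most $\tau\mu(P)$ so that finitely many cubes remain. The family $\cS_0$ discarded so far has $m(\cS_0)\le C\tau\mu(P)$.

Now delete cubes one at a time, as long as there is a remaining cube $S$ with
$$\sum_{S'\text{ remaining}}k(S,S')\,m(S')<\tfrac14c_1\eta L.$$
Let $\cS_1$ be the family deleted in this way. We estimate its mass by the double counting familiar from finding subgraphs of large minimum degree. In $\sum_{S\in\cS_1}m(S)d(S)$, the pairs with $S'\in\cS_0$ contribute at most $C\eta Lm(\cS_0)$, by \eqref{e-deg}. The pairs in which $S'$ was present when $S$ was deleted contribute at most $\frac14c_1\eta Lm(\cS_1)$. By symmetry, so do the pairs in which $S'$ was deleted before $S$. Hence
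$$c_1m(\cS_1)\le Cm(\cS_0)+\tfrac12c_1m(\cS_1),$$
and so $m(\cS_1)\le C\tau\mu(P)$.

Let the $Q_i$ be the interiors of the surviving cubes of all good cells. They are balanced, and
\begin{equation}\label{e-keep}
\mu(E\cap P)\ge(1-C\tau)\mu(P)\qquad\text{for every good cell }P.
\end{equation}
Statement (a) follows from \eqref{e-level} and $r=o(\ell)$.

\emph{Step 4: proof of {\rm(b)}.} Let $x\in\overline Q\setminus\bigcup Q_i$, and let $z\in Q_j^\circ$ be a nearest point of $E$. Then $|x-z|\ge\tau\ell(Q_j)$, so $\tau\ell(Q_j)+|z-y|\le3|x-y|$ for $y\in E$. By \eqref{e-own} and \eqref{e-level},
$$V(x)\le CU^{\mu|_Q}_{\tau\ell(Q_j)}(z)\le C\eta L.$$
If $x,y$ lie in the closure of one cell, then for small $\beta$,
$$G_Q(\Theta x,\Theta y)\ge|\Theta x-\Theta y|^{2-n}-(\tau\ell/2)^{2-n}\ge c|x-y|^{2-n}.$$
The lower bound on $\partial Q_i$ now follows from the deletion rule, since each surviving cube has at least half of its mass in its core.

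\emph{Step 5: proof of {\rm(c)}.} Let $x\in Q$ be within $\tau\ell/8$ of $\partial Q$. Then $\Theta x=x$. The positive harmonic function $H=G_Q(x,\cdot)$ satisfies $|\nabla\log H|\le C/(\tau\ell)$ on $Q'$. So $H(\Theta y)\ge e^{-C\beta/\tau}H(y')$ for $y,y'$ in one cell, and $\sup_{Q'}H\le e^{C/\tau}\inf_{Q'}H$. By \eqref{e-keep} and the bound for the cells which are not good,
$$V(x)\ge(1-C\tau)\,e^{-C\beta/\tau}\,(1-Ce^{C/\tau}\beta)\int_{Q^\circ}H\,d\mu.$$
Since $\tau=\eta^2$, the factor is at least $e^{-\eta}$ when $\eta$ and then $\beta$ are small.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{p-loc}
Let $\eta_0$ be less than a dimensional constant. For every sufficiently small cube $Q_0$ which is balanced for $\eta_0$, there is a continuous metric $g$ on $\R^n$ with $|g-\geuc|\le C(n)\sqrt{\eta_0}$ which is smooth with $\cR\ge0$ off a compact subset of $Q_0\cap\supp\mu$, and such that
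\begin{equation}\label{e-ext}
g=\Big(1-\frac1{L(Q_0)}\int_{Q_0^\circ}|x-y|^{2-n}\,d\mu(y)\Big)^{\frac4{n-2}}\geuc\qquad\text{outside }2Q_0.
\end{equation}
\end{prop}

\begin{proof}
Put $\kappa=2C_1$, and let $C_2,C_3$ be dimensional constants chosen below. Let $\ell_*(\eta)$ be the minimum of $\ell_0(\mu,\eta,e^{2k\eta/(n-2)})$ over the integers $1\le k\le C_3$. Assume $\ell(Q_0)\le\ell_*(\eta_0)$. Set $\eta_{j+1}=\eta_j/2$ if $2^{-j-1}\ell(Q_0)\le\ell_*(\eta_j/2)$, and $\eta_{j+1}=\eta_j$ otherwise. Then $\eta_j\to0$ and $2^{-j}\ell(Q_0)\le\ell_*(\eta_j)$.

We construct finite families $\cQ_j$ of disjoint cubes of side at most $2^{-j}\ell(Q_0)$, which are balanced with cores defined by $\eta_j$. We also construct smooth flat metrics $\gamma_j$ on $\R^n$, and continuous $\gamma_j$-superharmonic functions $u_j$ on the complement of these cores. For each $Q\in\cQ_j$ there will be numbers $a_Q,b_Q>0$ with the following properties.
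\begin{enumerate}
\item[(I)] $\gamma_j=b_Q^{-4/(n-2)}\geuc$ on $Q$, and $b_Q/a_Q=e^{k\eta_j}$ for an integer $1\le k\le C_3$.
\item[(II)] On $\overline Q\setminus Q^\circ$ we have $u_j=H_Q-\int G_Q(\cdot,y)\,d\omega_Q(y)$, where $H_Q\in C(\overline Q)$ is harmonic in $Q$ and
$$e^{-C_2\eta_j}a_Q\le H_Q\le a_Q,\qquad0\le\omega_Q\le\frac{\kappa b_Q^2}{a_QL(Q)}\,\mu|_{Q^\circ}.$$
\end{enumerate}

Start with $\cQ_0=\{Q_0\}$, $\gamma_0=\geuc$, $b_{Q_0}=1$ and $a_{Q_0}=e^{-\eta_0}$. Let $u_0$ be $a_{Q_0}$ times the bracket in \eqref{e-ext}. Since $\mu$ is slow, the bracket tends to $1$ uniformly off $Q_0$ as $\ell(Q_0)\to0$. So (I) and (II) hold for small $Q_0$.

Given step $j$, write $\eta=\eta_j$. Apply Lemma \ref{l-sel} to each $Q\in\cQ_j$ with $\lambda=(b_Q/a_Q)^{2/(n-2)}$. Let $\cQ_{j+1}$ consist of all the resulting cubes $Q_i$. In $Q$ put
$$\gamma_{j+1}=b_Q^{-\frac4{n-2}}\,\Theta^*\geuc,\qquad u_{j+1}=H_Q\circ\Theta-e^\eta\frac{\kappa b_Q^2}{a_QL(Q)}\,V,$$
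and change nothing outside the cubes of $\cQ_j$. The function $u_{j+1}$ is $\gamma_{j+1}$-harmonic in $Q\setminus E$. By (c) and (II), $u_{j+1}\le u_j$ near $\bigcup_{\cQ_j}\partial Q$, with equality on that set. The two flat metrics agree near that set. So $u_{j+1}$ satisfies the super-mean value inequality there, and is superharmonic.

For small $\eta_0$ we have $1\le e^\eta(b_Q/a_Q)^2\le2$. By (b) and (II),
\begin{equation}\label{e-u}
\begin{gathered}
e^{-(C_2+8C_1^2)\eta}a_Q\le u_{j+1}\le a_Q\quad\text{on }\overline Q\setminus\textstyle\bigcup Q_i,\\
u_{j+1}\le e^{-2\eta}a_Q\quad\text{on }\partial Q_i.
\end{gathered}
\end{equation}
By (a) and the gradient estimate for harmonic functions, $H_Q\circ\Theta$ oscillates by at most $C\eta a_Q$ on $\partial Q_i$. With (b), this gives
$$\min_{\partial Q_i}u_{j+1}\ge e^{-C_4\eta}\max_{\partial Q_i}u_{j+1}.$$
Here $C_4$ is independent of $C_2$ and $C_3$, once $\eta_0$ is small enough that the lower bound in \eqref{e-u} exceeds $a_Q/2$.

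Put $b_{Q_i}=a_Q$. Let $a_{Q_i}$ be the least number of the form $e^{-k\eta}a_Q$, $k\in\mathbb Z$, which is at least $\max_{\partial Q_i}u_{j+1}$. Choose
$$C_2=2(C_4+1),\qquad C_3=2(C_2+8C_1^2).$$
Since $\eta_j/\eta_{j+1}\in\{1,2\}$, property (I) for $Q_i$ follows from \eqref{e-u}.

As $\Theta$ is a $\lambda$-similarity on $Q_i$, the function $u_{j+1}$ has the form in (II) on $Q_i$. The bounds for $H_{Q_i}$ follow from the maximum principle. The measure $\omega_{Q_i}$ is the restriction of $\mu$ to $E\cap Q_i$ multiplied by
$$e^\eta\frac{\kappa b_Q^2}{a_QL(Q)}\,\lambda^{2-n}=\frac{e^\eta\kappa a_Q}{L(Q)}\le\frac{\kappa b_{Q_i}^2}{a_{Q_i}L(Q_i)}.$$
The inequality holds because $a_{Q_i}\le e^{-2\eta}a_Q$ and $L(Q_i)\le e^\eta L(Q)$. This completes the induction.

By (a), $K=\bigcap_j\bigcup_{Q\in\cQ_j}Q$ is a compact subset of $Q_0\cap\supp\mu$. Off $K$, the sequences $\gamma_j$ and $u_j$ are locally eventually constant. Their limits are a flat metric $\gamma$ and a positive continuous superharmonic function $u$. For $Q\in\cQ_j$, (I) and \eqref{e-u} give
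\begin{equation}\label{e-cont}
u^{\frac4{n-2}}\gamma=(u/b_Q)^{\frac4{n-2}}\,\Theta^*\geuc=\geuc+O(\sqrt{\eta_j})\qquad\text{on }\overline Q\setminus\textstyle\bigcup Q_i.
\end{equation}

The function $u$ is harmonic off the sets $\Gamma_j=\bigcup_{\cQ_j}\partial Q$. These are disjoint and compact, and form a locally finite family in $\R^n\setminus K$. Near each $\Gamma_j$, mollify $u$ with a small kernel which is radial for $\gamma$. This preserves superharmonicity, and by the mean value property it changes $u$ only in a thin neighborhood of $\Gamma_j$. We obtain a smooth superharmonic function $\tilde u$ for which \eqref{e-cont} still holds.

The metric $\tilde u^{4/(n-2)}\gamma$ has $\cR\ge0$. Since $\eta_j\to0$, it extends continuously to $K$ with value $\geuc$. Dividing it by $a_{Q_0}^{4/(n-2)}$ gives $g$.
\end{proof}

We also need many cubes on which the mass in \eqref{e-ext} is not too small.

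\begin{lma}\label{l-count}
There is $c>0$ such that, for some arbitrarily small $\ell$, there are at least $c\,\ell^{2-n+3/10}$ balanced cubes $Q$ of side $3\ell$ for which the balls $\overline B(x_Q,3\sqrt n\,\ell)$ are disjoint and
$$\mu(Q^\circ)\ge c\,\ell^{\,n-2+1/5}L(Q).$$
\end{lma}

\begin{proof}
Let $\delta=1/10$. Put $S(\ell)=\ell^{2-n}\sum\mu(P)^2$, summed over the dyadic cubes of side $\ell$. The energy of $\mu$ is infinite and is at most $C+C\sum_kS(2^{-k})$. So $S(\ell)\ge\ell^\delta$ for some arbitrarily small $\ell$.

Since $\sum\mu(3P)^2\le9^n\sum\mu(P)^2$, the cubes with $\mu(3P)>4^n\mu(P)$ contribute at most $S(\ell)/4$. So do the cubes with $\mu(P)<\frac14\ell^{n-2+\delta}$. By Lemma \ref{l-slow}(iii), each cube contributes at most $C\ell^{n-2-2\delta}$. Hence at least $c\ell^{2-n+3\delta}$ cubes are of neither kind. For these, $Q=\operatorname{int}3P$ is balanced and $L(Q)\le C\ell^{-\delta}$. A fixed proportion of them have disjoint balls.
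\end{proof}

\section{Singular metrics on closed manifolds}\label{s-cpt}

The next lemma transplants local examples into an arbitrary manifold. Its first step is Lohkamp's way of trading negative mass for positive scalar curvature \cite{Lo}. Write $B_r=B(0,r)\subset\R^n$.

\begin{lma}\label{l-implant}
Let $M$ be closed and $A>1$. There is $C$ such that the following holds for all small $\rho>0$. Suppose we are given at least $C\rho^{-n}$ disjoint smooth embeddings $\iota_i:\overline{B_1}\to M$, and metrics $g_i$ on $\R^n$ with $A^{-1}\geuc\le g_i\le A\geuc$. Assume that $g_i$ is smooth with $\cR\ge0$ off a compact set $K_i\subset B_1$, and that for $|x|\ge2$,
$$g_i=(1-\theta_iv_i)^{\frac4{n-2}}\geuc,\qquad v_i=\int|x-y|^{2-n}\,d\omega_i(y).$$
Here $\omega_i$ is a probability measure on $\overline{B_1}$ and $\rho/A\le\theta_i\le\frac12$. Then $M$ has an $L^\infty$ metric which is smooth with $\cR\ge1$ off $\bigcup\iota_i(K_i)$. It is continuous if the $g_i$ are.
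\end{lma}

\begin{proof}
For $|x|\ge2$ we have $v_i\le1$, $v_i\asymp|x|^{2-n}$ and $|\nabla v_i|\asymp|x|^{1-n}$. Let $c_0=4^{1-n}$, so that $v_i>2c_0$ for $2\le|x|\le3$. Fix a smooth function $\zeta$ which is constant on $(-\infty,c_0]$, equals the identity on $[2c_0,\infty)$, and has $\zeta''>0$ in between. Replace $v_i$ by $\zeta(v_i)$ for $|x|\ge2$, and note that $\Delta\zeta(v_i)=\zeta''(v_i)|\nabla v_i|^2$. After multiplication by a constant, the new metric $\hat g_i$ equals $\geuc$ outside a fixed ball $B_{R_0}$. It has $\cR\ge0$ off $K_i$, and $\cR\ge c\theta_i$ on a ball of radius $c$.

Fix a smooth metric $h$ on $M$ and a maximal $4\rho$-separated set $\{x_i\}$. It has at most $C\rho^{-n}$ points. Using cutoffs in normal coordinates on $B(x_i,2\rho)$, make $h$ Euclidean on each $B(x_i,\rho)$. The curvature stays bounded independently of $\rho$. In each Euclidean ball insert $\hat g_i$, with lengths scaled by $\rho/(2R_0)$.

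The resulting metric $\hat g$ is equivalent to $h$, uniformly in $\rho$. On its smooth part $\cR(\hat g)\ge f$, for a smooth function $f$ with $f\ge-C$ everywhere and $f\ge c/\rho$ on balls $B'_i\subset B(x_i,\rho)$ of radius $c\rho$. The balls $B(x_i,4\rho)$ cover $M$ with bounded overlap. The Poincar\'e inequality on them gives
$$\int_M\phi^2\le C\rho^2\int_M|\nabla\phi|^2+C\int_{\bigcup B_i'}\phi^2.$$
Hence the first eigenvalue $\lambda_1$ of $-\frac{4(n-1)}{n-2}\Delta_{\hat g}+f$ is positive for small $\rho$. By the De Giorgi--Nash--Moser theory, the first eigenfunction $\phi$ is continuous and positive on $M$. It is smooth where $\hat g$ is, and there
$$\cR\big(\phi^{\frac4{n-2}}\hat g\big)\ge\lambda_1\phi^{-\frac4{n-2}}.$$
After scaling, $\cR\ge1$.

If $M$ is orientable, choose the normal coordinates at $x_i$ to have the same orientation as $\iota_i$. By the disc theorem \cite{Pa}, there is a diffeomorphism of $M$ which takes each $\iota_i$ that was used to the corresponding inserted copy of $\overline{B_1}$. Pull the metric back by it.
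\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $g(t)$ be the flow of Proposition \ref{p-h}. By Theorem \ref{t-flow}, $\cR(g(t))\ge\sigma_0$. From here the argument is that of Lee and Tam \cite{LT}.

Put $c(t)=1-\frac2n\sigma_0t$. The maximum principle, applied from times tending to zero, gives $\cR(g(t))\ge\sigma_0/c(t)$. By \eqref{e-evol}, $\mathrm{Vol}(M,g(t))\le c(t)^{n/2}$. So the unit volume rescaling of $g(t)$ has $\cR\ge\sigma_0$, and is therefore Einstein with $\cR=\sigma_0$. It follows that this rescaling is $\hat g(t)=g(t)/c(t)$, and that $\partial_t\hat g=L_W\hat g$. Thus $\hat g(t)=\Psi_t^*G$, where $G=\hat g(T)$ and the $\Psi_t$ are diffeomorphisms.

The maps $\Psi_t$ are uniformly bi-Lipschitz, and $\hat g(t)\to g_0$ uniformly. So along a sequence $t\to0$ they converge to a bi-Lipschitz isometry $\Psi:(M,d_{g_0})\to(M,d_G)$. By the Myers--Steenrod theorem, $\Psi$ is smooth off $\Sigma$ and $\Psi^*G=g_0$ there.

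(b) By Lemma \ref{l-polar}, $\Sigma$ carries a slow probability measure $\mu$ with polar support in a chart. Fix $\eta_0$, and apply Proposition \ref{p-loc} to each cube $Q$ of Lemma \ref{l-count}. Rescale the ball $B(x_Q,3\sqrt n\,\ell)$ to $B_1$. We obtain metrics as in Lemma \ref{l-implant}, with
$$c\,\ell^{1/5}\le\theta_Q=\frac{\mu(Q^\circ)}{(3\sqrt n\,\ell)^{n-2}L(Q)}=o(1).$$
Take $\rho=\ell^{1/5}$. We need $C\ell^{-n/5}$ cubes and have $c\,\ell^{2-n+3/10}$. Since $n-2-\frac3{10}>\frac n5$ for $n\ge3$, Lemma \ref{l-implant} applies when $\ell$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{l-slow}(iii), a slow measure vanishes on every set of Hausdorff dimension less than $n-2$. This gives (i). Part (ii) follows from Lemma \ref{l-polar}.

For (iii), choose a smooth increasing concave function $\phi$ with $\phi'(t)\to0$ and $\phi(t)\ge-\log\omega(e^{-t})$ for large $t$. Put $\Lambda(r)=e^{\phi(-\log r)}$, so that $\Lambda(2r)/\Lambda(r)\to1$ as $r\to0$. For large $k$ define small numbers $s_k$ by $s_k^{n-2}\Lambda(s_k)=2^{-nk}$. Then $s_{k+1}/s_k\to2^{-n/(n-2)}<\frac12$.

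In a chart, form the Cantor set $\Sigma$ obtained by replacing each cube of side $s_k$ by its $2^n$ corner cubes of side $s_{k+1}$. Then $\mathrm{Vol}(\Sigma(r))\le Cr^2/\Lambda(r)\le Cr^2\omega(r)$. The natural measure satisfies $\mu(B(x,r))\asymp r^{n-2}\Lambda(r)$ for $x\in\Sigma$ and $r\le r_0$. Within distance $r$ of $\Sigma$, we therefore have
$$\frac{U_r}{\Lambda(r)}\ge c\int_r^{r_0}\frac{\Lambda(s)}{\Lambda(r)}\,\frac{ds}s\to\infty.$$
So $\mu$ is slow.
\end{proof}

\section{Positive mass theorem and the $L^\infty$ threshold}\label{s-af}

We use the smooth positive mass theorem \cite[Theorem 5.3]{SY}; see also \cite{BW}. It states that every end of a smooth AF manifold with $\cR\ge0$ has nonnegative mass, and that an end of zero mass occurs only for Euclidean space.

\begin{proof}[Proof of Theorem \ref{pmt}]
By Theorem \ref{t-flow}, the AF metrics $g(t)$ of Proposition \ref{p-h} have $\cR\ge0$. So $m(g_0)\ge m(g(t))\ge0$ on each end. If $m(g_0)=0$ on some end, then every $(M,g(t))$ is Euclidean. Letting $t\to0$ and using Proposition \ref{p-h}(i) gives the rigidity statement.

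For the converse, take $\mu$ from Lemma \ref{l-polar} and a small cube $Q_0$ from Lemma \ref{l-count}. The metric of Proposition \ref{p-loc} is AF with mass $-2\mu(Q_0^\circ)/L(Q_0)<0$. The number $\eta_0$ may be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linfty}]
Fix $\gamma\in(0,1)$ with $\frac{(n-1)(n-2)}{n-\gamma}<s$. This is possible because $\frac{(n-1)(n-2)}n=n-3+\frac2n$. Below, $o(1)$ refers to $N\to\infty$.

Let $\{p_i\}$ be a maximal $1/N$-separated subset of the unit sphere. Let $m_i\asymp N^{1-n}$ be the areas of its Voronoi cells, normalized to have sum $1$. Put
$$\delta=N^{\gamma-1},\qquad u(x)=1+\delta-\sum_im_i|x-p_i|^{2-n}.$$
The potential of the normalized surface measure is $\min(1,|x|^{2-n})$. If $p_i$ is nearest to $x$, then
\begin{equation}\label{e-sum}
\Big|\sum_{k\ne i}m_k|x-p_k|^{2-n}-\min(1,|x|^{2-n})\Big|\le\frac{C\log N}N=o(\delta).
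\end{equation}
Indeed, the boundedly many cells within $10/N$ of $x$ contribute $O(1/N)$ to both terms. Every other cell gives an error at most $CN^{-n}|x-p_k|^{1-n}$.

Let $\rho_i=(m_i/\delta)^{1/(n-2)}=o(1/N)$ and $T_i(z)=p_i+2\rho_iz$. By \eqref{e-sum}, $u>0$ outside $\bigcup T_i(B_2)$. Also, for $\frac32\le|z|\le5$,
$$u(T_iz)=\delta\big(1-|2z|^{2-n}+o(1)\big),\qquad u(z)=1-|z|^{2-n}+o(1).$$
The ratio $(1-|2z|^{2-n})/(1-|z|^{2-n})$ is strictly decreasing in $|z|$. Let $K$ be its value at $|z|=3$. For large $N$, we have $K\delta u<u\circ T_i$ near $|z|=2$, and the reverse inequality near $|z|=4$.

On $2\le|z|\le4$, replace $u\circ T_i$ by a regularized minimum of these two harmonic functions. We obtain a smooth positive superharmonic function $v$ on $\R^n\setminus\bigcup T_i(B_2)$. It equals $u$ for $|x|\ge\frac32$, and $v\circ T_i=K\delta v$ near $\partial B_2$. So $g_*=v^{4/(n-2)}\geuc$ has $\cR\ge0$, and near $\partial B_2$,
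$$T_i^*g_*=s_i^2g_*,\qquad s_i=2\rho_i(K\delta)^{\frac2{n-2}}\asymp N^{-\frac{n-\gamma}{n-2}}.$$

Put $S_i(z)=p_i+s_iz$. Since $s_i<2\rho_i$, there is a diffeomorphism $\psi$ of $\R^n$, radial in each $T_i(B_4)$ and equal to the identity elsewhere, with $\psi\circ S_i=T_i$ on $B_3$. The metric $g=\psi^*g_*$ is defined outside $\bigcup S_i(B_2)$ and satisfies $S_i^*g=s_i^2g$ near $\partial B_2$. Imposing this relation on all of $B_2$ extends $g$ smoothly, with $\cR\ge0$, to the complement of the attractor $\Sigma$ of the similarities $S_i$.

The Euclidean metric satisfies the same relation. So the coefficients of $g$ on $B_2\setminus\Sigma$ take only values which they take on the compact set $\overline{B_2}\setminus\bigcup S_i(B_2)$. Hence $g$ is an $L^\infty$ metric. Its mass is negative, since $u=1+\delta-|x|^{2-n}+O(|x|^{1-n})$ at infinity.

The balls $S_i(\overline{B_2})$ are disjoint. So the Hausdorff, Minkowski and Assouad dimensions of $\Sigma$ all equal the number $d$ with $\sum s_i^d=1$. The number of terms is comparable to $N^{n-1}$. Therefore
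$$d\to\frac{(n-1)(n-2)}{n-\gamma}<s\qquad\text{as }N\to\infty.$$
This proves the first statement.

After the dilation $x\mapsto x/2$ and multiplication by a constant, $g$ has the form required in Lemma \ref{l-implant}, with $\theta=2^{2-n}/(1+\delta)$. Applying that lemma to finitely many copies of $g$ proves the second statement.
\end{proof}

\end{document}
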